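\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Int}{Int}
\newcommand{\R}{\mathbb R}
\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Fooling intersections of low-weight halfspaces\\ with polylogarithmic seed length}
\author{Claude}
\date{Autonomous unpublished manuscript}

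\begin{document}
\maketitle

\begin{abstract}
Central limit theorems have led to pseudorandom generators for intersections of $m$ halfspaces over $\cube$ whose seed length is polylogarithmic in $m$ and $n$. The seed length of these generators is polynomial in the inverse of the error $\delta$, even for intersections of majorities, whereas a single halfspace and a CNF formula can each be fooled at a cost polylogarithmic in $1/\delta$. We close this gap for halfspaces of low weight. For integer weights bounded by $W$, we give an explicit generator with seed length $W^4\log^{O(1)}(nmW/\delta)$. As a consequence, the fraction of feasible points of a $0/1$ integer program with bounded coefficients can be approximated deterministically, in quasi-polynomial time, to a quasi-polynomially small error. The proof rests on a switching lemma for polytopes. We derive it from a geometric property of the Gaussian measure, which we carry over to the cube by a Gaussian comparison inequality with multiplicative error.
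\end{abstract}

\section{Introduction}

Let $w_1,\dots,w_m\in\R^n$ and $\theta_1,\dots,\theta_m\in\R$. Consider the polytope
\begin{equation}\label{eq:P}
P:=\{x\in\R^n:\ip{w_l}{x}\le\theta_l\text{ for }l=1,\dots,m\},
\end{equation}
and let $f:\cube\to\{0,1\}$ be its indicator function on the cube. We look for an explicit map $G:\{0,1\}^r\to\cube$, not depending on $P$, such that
\begin{equation}\label{eq:fool}
|\E f(G(U))-\E f(X)|\le\delta,
\end{equation}
where $U$ and $X$ are uniform on $\{0,1\}^r$ and $\cube$. In this case the generator $G$ is said to $\delta$-fool $f$ with seed length $r$. By running through all seeds, one obtains a deterministic estimate of the fraction of feasible points of the integer program \eqref{eq:P}. This takes quasi-polynomial time when $r$ is polylogarithmic.

Two special cases are well understood. For $m=1$, Meka and Zuckerman \cite{MZ13} obtained a seed length polylogarithmic in $n/\delta$, and Gopalan, Kane and Meka \cite{GKM18} brought it down to $\log(n/\delta)$ up to iterated logarithms. If every constraint is a clause, so that $f$ is a CNF formula, then $r=O(\log^2(m/\delta)\log n)$ suffices by a theorem of Bazzi \cite{Ba09}; see also Razborov \cite{Ra09}. For general polytopes, Gopalan, O'Donnell, Wu and Zuckerman \cite{GOWZ10} achieved
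\[
r=O\bigl((m\log(m/\delta)+\log n)\log(m/\delta)\bigr),
\]
which is useful only if $m<n$. Harsha, Klivans and Meka \cite{HKM12} made the dependence on $m$ polylogarithmic for regular halfspaces by proving a high-dimensional central limit theorem. Servedio and Tan \cite{ST17} then treated \emph{halfspaces of weight $W$}, that is, halfspaces with integer coefficients bounded by $W$ in absolute value, and obtained
\begin{equation}\label{eq:ST}
r=\poly(\log n,\log m,W,1/\delta).
\end{equation}
Already for $W=1$, this class contains CNF formulas, intersections of majorities and systems of cardinality constraints. O'Donnell, Servedio and Tan \cite{OST22} removed the condition on the weights, with $r=\poly(\log m,1/\delta)\log n$.

The last three results are polynomial in $1/\delta$ and give nothing for $\delta=1/n$. In this range, Kabanets, Koroth, Lu, Myrisiotis and Oliveira \cite{KKLMO20} proved
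\begin{equation}\label{eq:KKLMO}
r=O\bigl(n^{1/2}m^{1/4}\log n\log(n/\delta)\bigr).
\end{equation}
We know of no better published bound for an intersection of $n$ majorities and $\delta=1/n$. This leaves the question of whether Bazzi's polylogarithmic dependence on all of $n$, $m$ and $1/\delta$ extends from clauses to halfspaces of low weight.

We answer this question affirmatively. Theorem \ref{thm:prg} gives, for intersections of $m$ halfspaces of weight $W$, the seed length
\[
r=W^4\log^{O(1)}(nmW/\delta).
\]
This improves the dependence on $\delta$ in \eqref{eq:ST} exponentially. For bounded $W$ and $m=1/\delta=n$, it replaces the bound $n^{3/4+o(1)}$ in \eqref{eq:KKLMO} by a power of $\log n$. We do not settle the corresponding question for arbitrary weights, since our bound is polynomial in $W$.

A better rate in the central limit theorem would not by itself prove such a result. Gaussian approximation over polytopes is now known to hold at the rate $n^{-1/2}$, up to logarithms, without assumptions on the smallest eigenvalue of the covariance matrix; see Chernozhukov, Chetverikov, Kato and Koike \cite{CCKK26} and Lopes and Masini \cite{LM26}. But a single majority has mass of order $n^{-1/2}$ next to its boundary. So the boundary layer of $P$, which the earlier arguments discard, has to be analyzed. This layer is complicated, because many nearly parallel constraints may be nearly tight at once, on many different scales.

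We show that at all but a $\delta$ fraction of the points, the nearly tight constraints lie close to a subspace of polylogarithmic dimension. We first prove this for the Gaussian measure, using convexity. We then pass to the cube through a comparison inequality that loses a constant \emph{factor}, so that very small probabilities stay very small. It follows that after a random restriction, $f$ is computed, with high probability, by querying a few linear forms and evaluating a narrow CNF formula. Functions of this kind can be fooled with known tools, and the iterated restrictions of Ajtai and Wigderson \cite{AW85} finish the construction.

Section \ref{sec:main} contains the statements: the structure theorem in Section \ref{sec:structure}, the switching lemma in Section \ref{sec:switch} and the generator in Section \ref{sec:prg}. The first is proved in Section \ref{sec:proof1} and the other two in Section \ref{sec:proof2}. The results that we quote from the literature are listed in the appendix.

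\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$. The Euclidean norm is $|\cdot|$ and the maximum norm is $\|\cdot\|_\infty$. For a linear subspace $H$, the orthogonal projection onto $H$ is $\Pi_H$, and $\dist(w,H)=|w-\Pi_Hw|$. For $z\in\R^n$ and $T\subset[n]$, the vector $z_T$ agrees with $z$ on $T$ and vanishes elsewhere. The standard Gaussian measure of a Euclidean space is $\gamma$, and $Z$ has law $\gamma$. The vectors $X$ and $Y$ are independent and uniform on $\cube$. For a random variable $\xi$ we set $\|\xi\|_k=(\E|\xi|^k)^{1/k}$. The letter $C$ stands for a positive universal constant that may change from line to line, and $a\lesssim b$ means $a\le Cb$. The width of a CNF formula is the largest number of literals in a clause.

\section{Main results}\label{sec:main}

From now on, $P$ and $f$ are as in \eqref{eq:P}, $W\ge1$ is an integer with $\|w_l\|_\infty\le W$ for all $l$, and $\delta\in(0,1)$. We put
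\[
L:=\log(4nmW/\delta),\qquad s_l(x):=\theta_l-\ip{w_l}{x},
\]
and call $s_l(x)$ the slack of the $l$-th constraint at $x$.

\subsection{Structure of the nearly tight constraints}\label{sec:structure}

Our first result does not need integer weights. It says that the smaller the slack of a constraint is, the closer its normal lies to one low-dimensional subspace, which may depend on the point.

\begin{theorem}[Low rank of the nearly tight constraints]\label{thm:structure}
There is a universal constant $C$ with the following property. For all but at most $\delta2^n$ points $x\in P\cap\cube$, there is a subspace $H\subset\R^n$ such that $\dim H\le CL^3$ and
\begin{equation}\label{eq:structure}
\dist(w_l,H)\le C\bigl(L^8s_l(x)+WL^{104}\bigr)\qquad\text{for all }l\in[m].
\end{equation}
\end{theorem}

Note that $|w_l|$ can be as large as $W\sqrt n$. We have made no effort to reduce the powers of $L$ anywhere in the paper.

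\begin{example}[Nearly parallel constraints]
If the $w_l$ are small perturbations of one vector, then all $m$ constraints can be nearly tight together. So one cannot bound the number of nearly tight constraints. Once the common direction is included in $H$, the perturbations form a new system on a smaller scale, and the same phenomenon can recur. Inequality \eqref{eq:structure} covers all these scales at once.
\end{example}

\begin{example}[Sparse constraints]
The additive term in \eqref{eq:structure} cannot be dropped. For the constraints $x_l\le1$, $l\in[n]$, about $n/2$ orthogonal constraints have slack zero at a typical point of the cube.
\end{example}

\begin{rmk}[Proof strategy]
For the Gaussian measure, \eqref{eq:structure} holds without the additive term (Proposition \ref{prop:gauss}). The proof alternates between two steps. If the polytope does not contain the unit ball, we condition on one linear form, and with constant probability the resulting section is empty. If it does contain the unit ball, then its boundary layer carries at most half of its measure, and this layer splits into polytopes to which we apply the argument again.

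Our comparison inequality (Proposition \ref{prop:compare}) applies to test functions that may vary on the scale $W\poly(L)$ along a few given directions and vary slowly along the others. The directions relevant to Theorem \ref{thm:structure} depend on $x$. We therefore select them by a smooth partition of unity and compare each piece separately. There are quasi-polynomially many pieces, which is harmless because the error is multiplicative.
\end{rmk}

\subsection{A switching lemma for polytopes}\label{sec:switch}

For $T\subset[n]$ and $y\in\cube$, define the restricted function $f_{T,y}(z):=f(z_T+y_{T^c})$, $z\in\cube$. We call a random set $T$ \emph{$(k,p)$-random} if the events $\{i\in T\}$ are $k$-wise independent and have probability $p$.

\begin{definition}[Query trees]
A \emph{$T$-query} asks for the value of $\ip{w_l}{z_T}$ for one $l\in[m]$. A \emph{$(q,h)$-tree over $T$} makes at most $q$ adaptive $T$-queries and then outputs the value at $z$ of a CNF formula of width at most $h$. The formula may depend on the answers and may be constant.
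\end{definition}

The next result plays the role that H{\aa}stad's switching lemma \cite{Ha86} plays for CNF formulas.

\begin{theorem}[Switching lemma]\label{thm:switch}
Suppose that $w_1,\dots,w_m\in\mathbb Z^n$. There are positive integers $k,q,h$ and a number $p\in\{2^{-1},2^{-2},\dots\}$, depending only on $n,m,W,\delta$ and satisfying
\[
k\lesssim L^5,\qquad q\lesssim L^5,\qquad h\lesssim W^2L^{218},\qquad 1/p\lesssim L^{21},
\]
and there are functions $g_{T,y}$ and $e_T$ on $\cube$, with the following properties.
\begin{enumerate}
\item[(a)] $g_{T,y}$ is computed by a $(q,h)$-tree over $T$.
\item[(b)] $e_T$ is a sum of at most $(m+1)^q$ functions with values in $\{0,1\}$, each determined by at most $q$ fixed $T$-queries, and $g_{T,y}\le f_{T,y}+e_T$ pointwise.
\item[(c)] If $T$ is $(k,p)$-random and independent of $(X,Y)$, then
\[
\E e_T(X)\le\delta,\qquad \Pr\bigl(g_{T,Y}(X)\ne f_{T,Y}(X)\bigr)\le2\delta.
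\]
\end{enumerate}
\end{theorem}

\begin{rmk}[Role of integrality]
The tree keeps querying constraints whose status is still in doubt. By Theorem \ref{thm:structure}, it soon reaches a state in which all doubtful constraints lie within distance $W\poly(L)$ of the span of the queried ones. Integrality enters here, since a short integer vector is sparse.
\end{rmk}

\subsection{The generator}\label{sec:prg}

\begin{theorem}[Pseudorandom generator]\label{thm:prg}
There is a universal constant $a$ such that, for all $n,m,W$ and $\delta$, there is a generator $G:\{0,1\}^r\to\cube$ with
\[
r\lesssim W^4L^a
\]
that $\delta$-fools every intersection of $m$ halfspaces of weight $W$. It is computable in time $\poly(n,r)$.
\end{theorem}

The proof gives $a=462$. The substitution $x\mapsto(x+1)/2$ turns a program over $\{0,1\}^n$ into one over $\cube$ with the same coefficient matrix. Enumerating the seeds therefore yields the following.

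\begin{corollary}[Deterministic approximate counting]\label{cor:count}
Given a system of $m$ linear inequalities over $\{0,1\}^n$ whose coefficient matrix has integer entries bounded by $W$, one can compute the fraction of feasible points to additive error $\delta$ in deterministic time $\exp(O(W^4L^a))$. In the same time one can find a feasible point, provided that this fraction exceeds $\delta$.
\end{corollary}

Since exponentially small errors are affordable, we can also leave the class of convex sets.

\begin{corollary}[Boolean combinations]\label{cor:boolean}
Let $f_1,\dots,f_b$ be intersections of $m$ halfspaces of weight $W$. All functions $F(f_1,\dots,f_b)$ with $F:\{0,1\}^b\to\{0,1\}$ are $\delta$-fooled by an explicit generator with seed length $O(W^4(b+L)^a)$.
\end{corollary}

\section{Proofs for Section \ref{sec:structure}}\label{sec:proof1}

\subsection{The Gaussian case}

We start with polytopes that contain the unit ball $B$ centered at the origin. The argument studies the projection of a Gaussian vector onto dilates of the polytope. It uses the relation between face dimension and Gaussian integration by parts, which is familiar from shape-restricted regression \cite{MW00}. The mean squared distance that appears below is the Gaussian codimension studied by Courtade \cite{Co26}.

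\begin{lemma}\label{lem:shrink}
There is a universal constant $c_0\in(0,1)$ with the following property. Let $Q\supset B$ be an intersection of at most $M$ closed halfspaces, and let $\Delta\ge\max\{2,\log(2M)\}$. If $\gamma(Q)\ge e^{-\Delta}$, then
\[
\gamma\bigl((1-c_0\Delta^{-4})Q\bigr)\ge\gamma(Q)/2.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} For $s>0$, let $\pi_s$ be the metric projection onto $sQ$, so that $\pi_s(x)=s\pi_1(x/s)$, and let $v_s(x)=x-\pi_s(x)$. Let $H_s(x)$ be the span of the normals of the constraints that are active at $\pi_s(x)$. Then $v_s(x)\in H_s(x)$. The map $\pi_s$ is $1$-Lipschitz and piecewise affine, and its derivative is $I-\Pi_{H_s(x)}$ for almost every $x$. Hence, almost everywhere,
\begin{equation}\label{eq:dpi}
\partial_s\pi_s(x)=\frac{\pi_s(x)-(I-\Pi_{H_s(x)})x}{s}=\frac{\Pi_{H_s(x)}\pi_s(x)}{s}.
\end{equation}
Since $0\in Q$, we have $\ip{v_s}{\pi_s}\ge0$. Together with $\Pi_{H_s}x=v_s+\Pi_{H_s}\pi_s$, this gives
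\begin{equation}\label{eq:short}
|\pi_s(x)|\le|x|,\qquad|\Pi_{H_s(x)}\pi_s(x)|\le|\Pi_{H_s(x)}x|.
\end{equation}

In the rest of this step, all these maps are evaluated at $Z$. Put $N(s)=\E\dim H_s$ and $\varphi(s)=\E|v_s|^2$. The divergence of $v_s$ is $\dim H_s$, so integration by parts gives $N(s)=\E\ip{Z}{v_s}$. By \eqref{eq:dpi} and \eqref{eq:short}, the functions $N$ and $\varphi$ are locally Lipschitz, and for almost every $s$,
\begin{equation}\label{eq:ode}
\varphi'(s)=-\frac2s\E\ip{v_s}{\pi_s}\le0,\qquad
N(s)=\varphi(s)-\frac s2\varphi'(s),\qquad
-N'(s)\le\frac1s\E|\Pi_{H_s}Z|^2.
\end{equation}
To bound the last expectation, let $V_S$ be the span of the normals indexed by $S\subset[M]$, and set
\[
\Sigma=\sum_{S\subset[M]}(2M)^{-|S|}\exp(|\Pi_{V_S}Z|^2/4).
\]
Since $\E\exp(|\Pi_{V_S}Z|^2/4)\le2^{|S|/2}$, we have $\E\Sigma\le e$, and so $\E\log\Sigma\le1$. Moreover $H_s=V_S$ for some $S$ with $|S|=\dim H_s$. Therefore $|\Pi_{H_s}Z|^2/4\le\log(2M)\dim H_s+\log\Sigma$, which gives
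\begin{equation}\label{eq:chi}
\E|\Pi_{H_s}Z|^2\le4\Delta(N(s)+1).
\end{equation}

By Lemma \ref{lem:gauss-tools}(a), $\varphi(1)\le2\Delta$. The first two relations in \eqref{eq:ode} then give $\int_1^{1+1/\Delta}N(s)\,ds\le3\Delta$. Thus $N(s_1)\le3\Delta^2$ for some $s_1\in[1,1+1/\Delta]$. The third relation and \eqref{eq:chi} give $-N'\le8\Delta(N+1)$ on $[1/2,\infty)$. With $s_0:=1-1/\Delta$, Gronwall's inequality yields
\begin{equation}\label{eq:N0}
\varphi(s_0)\le N(s_0)\le N_0:=4e^{16}\Delta^2.
\end{equation}

\textbf{Step 2.} Let $\Omega=\{x:\dim H_{s_0}(x)\le4N_0,\ |v_{s_0}(x)|^2\le4N_0\}$. By \eqref{eq:N0} and Markov's inequality, $\gamma(\Omega)\ge1/2$. Set $\vartheta=1/(4\Delta\sqrt{N_0})$ and $\Psi=\pi_{s_0}+\vartheta v_{s_0}$. Since $B\subset Q$,
\[
\Psi(\Omega)\subset s_0Q+\frac{1}{2\Delta}B\subset\Bigl(1-\frac1{2\Delta}\Bigr)Q.
\]
The map $\Psi$ is injective because $\pi_{s_0}\circ\Psi=\pi_{s_0}$. It is piecewise affine with Jacobian $\vartheta^{\dim H_{s_0}}$, and $|\Psi(x)|\le|x|$ by \eqref{eq:short}. A change of variables gives
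\[
\gamma\Bigl(\bigl(1-\tfrac1{2\Delta}\bigr)Q\Bigr)\ge\tfrac12\vartheta^{4N_0}\ge e^{-C\Delta^3}.
\]
By Lemma \ref{lem:gauss-tools}(b), $s\mapsto\gamma(sQ)$ is log-concave. Hence, for $0\le\eta\le1/(2\Delta)$,
\[
\gamma((1-\eta)Q)\ge\gamma(Q)^{1-2\eta\Delta}e^{-2C\eta\Delta^4}\ge\gamma(Q)e^{-2C\eta\Delta^4}.
\]
Take $\eta=c_0\Delta^{-4}$ with $c_0$ small.
\end{proof}

\begin{proposition}[Gaussian version of Theorem \ref{thm:structure}]\label{prop:gauss}
There are an integer $D\ge1$ and a number $\eta_0\in(0,1)$, depending only on $m$ and $\delta$, with $D\lesssim\log^2(4m/\delta)$ and $1/\eta_0\lesssim\log^8(4m/\delta)$, such that the following holds for every $P$ of the form \eqref{eq:P}. Outside a set of Gaussian measure at most $\delta$, every $x\in P$ admits a subspace $H$ with $\dim H\le D$ and
\[
\eta_0\dist(w_l,H)\le s_l(x)\qquad\text{for all }l\in[m].
\]
\end{proposition}

\begin{proof}
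Let $\mathcal Q$ be the class of all subsets of Euclidean spaces that are obtained by restricting each of $m$ linear forms to a closed, possibly unbounded, interval. Fix $\Delta\ge\max\{2,\log(4m)\}$ and put $\eta_0=c_0\Delta^{-4}$. For $Q\in\mathcal Q$ and an integer $u\ge0$, let $\Int_u(Q)$ be the set of $x$ for which there is a subspace $H$ with $\dim H\le u$ and
\[
x+v\in Q\qquad\text{for all }v\in H^\perp\text{ with }|v|\le\eta_0.
\]
This set is closed, and it increases with $Q$. Put $b_u(Q)=\gamma(Q\setminus\Int_u(Q))$, and let $\rho<1$ be the standard Gaussian measure of $(-\infty,1]$. We claim that for all integers $k,u\ge0$ and all $Q\in\mathcal Q$,
\begin{equation}\label{eq:induct}
b_u(Q)\le2^{-k}\gamma(Q)+(2m)^k(\rho^u+e^{-\Delta}).
\end{equation}
This is clear if $k=0$, if $u=0$ or if $\gamma(Q)<e^{-\Delta}$. In the remaining situation we use induction on $k+u$.

\emph{Case 1: $B\not\subset Q$.} By separation, there is a unit vector $e$ with $Q\subset\{x:\ip ex\le1\}$. The sections $Q_\xi=\{y\in e^\perp:y+\xi e\in Q\}$ belong to $\mathcal Q$, and $y\in\Int_{u-1}(Q_\xi)$ implies $y+\xi e\in\Int_u(Q)$. Therefore
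\[
b_u(Q)\le\int_{-\infty}^1b_{u-1}(Q_\xi)\,\gamma(d\xi)\le2^{-k}\gamma(Q)+\rho(2m)^k(\rho^{u-1}+e^{-\Delta}),
\]
which implies \eqref{eq:induct}.

\emph{Case 2: $B\subset Q$.} Then $(1-\eta_0)Q\subset\Int_0(Q)$. Write $Q=\{x:\ip{v_j}{x}\le c_j,\ j\in[M]\}$, where $M\le2m$ and each $v_j$ is, up to sign, one of the nonzero forms defining $Q$. Set
\[
Q_j=\bigl\{x\in Q:\ip{v_j}x\ge(1-\eta_0)c_j,\ \ip{v_i}x\le(1-\eta_0)c_i\text{ for all }i<j\bigr\}.
\]
These sets belong to $\mathcal Q$, and they partition $Q\setminus(1-\eta_0)Q$ up to null sets. Lemma \ref{lem:shrink} gives $\sum_j\gamma(Q_j)\le\gamma(Q)/2$. Hence
\[
b_u(Q)\le\sum_jb_u(Q_j)\le2^{-(k-1)}\frac{\gamma(Q)}2+2m(2m)^{k-1}(\rho^u+e^{-\Delta}),
\]
and \eqref{eq:induct} is proved.

Now take $k=\lceil\log_2(2/\delta)\rceil$ and $u=\Delta=D=\lceil C\log^2(4m/\delta)\rceil$ with $C$ large. Then $b_D(P)\le\delta$. If $x\in\Int_D(P)$ with the subspace $H$, then $\ip{w_l}v\le s_l(x)$ for all $v\in H^\perp$ with $|v|\le\eta_0$. Maximizing over $v$ gives the assertion.
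\end{proof}

\subsection{Regularized distances}

The coefficients of an orthogonal projection onto a span of normals can be very large. For this reason we use ridge regression instead. Fix $\lambda\ge W$. For a tuple $J=(j_1,\dots,j_t)$ of elements of $[m]$, possibly empty and possibly with repetitions, let $H_J$ be the span of $w_{j_1},\dots,w_{j_t}$, and write $J_k=(j_1,\dots,j_k)$. Define
\begin{equation}\label{eq:sigma}
\sigma_l(J)^2:=\lambda^2+\min_{\alpha\in\R^t}\Bigl\{\Bigl|w_l-\sum_{k=1}^t\alpha_kw_{j_k}\Bigr|^2+\lambda^2|\alpha|^2\Bigr\}.
\end{equation}
Let $\alpha_l(J)$ be the minimizer and let $r_l(J)=w_l-\sum_k\alpha_{lk}(J)w_{j_k}$ be the residual. The number $\sigma_l(J)$ does not increase when $J$ is extended, and
\begin{equation}\label{eq:sigma-basic}
\max\{\lambda,\dist(w_l,H_J)\}\le\sigma_l(J)\le2n\lambda,\qquad|r_l(J)|^2+\lambda^2|\alpha_l(J)|^2\le\sigma_l(J)^2.
\end{equation}
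If $J$ has length at most $t$, where $t\ge1$, then also
\begin{equation}\label{eq:regular}
\|r_l(J)\|_\infty\le W+\sqrt t\,W|\alpha_l(J)|\le\frac{2\sqrt t\,W}{\lambda}\sigma_l(J).
\end{equation}

The next lemma bounds the length of a sequence of normals in which each one is much closer to a fixed subspace than to its predecessors.

\begin{lemma}\label{lem:volume}
Let $H$ be a subspace with $\dim H\le D$, where $D\ge1$ is an integer. Let $J=(j_1,\dots,j_t)$ and $\tau_k=\sigma_{j_k}(J_{k-1})$. If
\[
\lambda\le\tau_k/4\quad\text{and}\quad\dist(w_{j_k},H)\le\tau_k/4\qquad\text{for all }k\in[t],
\]
then $t\le2D\log_2(2n)$.
\end{lemma}

\begin{proof}
We may suppose that $t\ge2D$. Let $e_1,\dots,e_t$ be the standard basis of $\R^t$, and put $z_k=(w_{j_k},\lambda e_k)/\tau_k\in\R^{n+t}$. By \eqref{eq:sigma}, $z_k$ is at distance exactly $1$ from the span of $z_1,\dots,z_{k-1}$. So the Gram matrix of $z_1,\dots,z_t$ has determinant $1$. Its trace is at most $tn$. Each $z_k$ has squared distance at most $1/8$ from $H\times\{0\}$, so by the Eckart--Young theorem its $t-D$ smallest eigenvalues sum to at most $t/8$. The AM--GM inequality gives
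\[
1\le\Bigl(\frac{tn}D\Bigr)^D\Bigl(\frac{t}{8(t-D)}\Bigr)^{t-D}\le\Bigl(\frac{tn}D\Bigr)^D2^{-t}.
\]
Thus $u=t/D$ satisfies $2^u\le nu\le2n\,2^{u/2}$, that is, $u\le2\log_2(2n)$.
\end{proof}

\subsection{A Gaussian comparison inequality with multiplicative error}

Let $A$ be the $m\times n$ matrix with rows $w_1,\dots,w_m$. For a tuple $J$ and $\zeta\in\mathbb C^m$, put $\|\zeta\|_J=\max_l|\zeta_l|/\sigma_l(J)$.

\begin{definition}[Stable function]
A function $\omega:\R^m\to[0,1]$ is \emph{$(J,\beta)$-stable} if it extends holomorphically to $\{s+\zeta:s\in\R^m,\ \|\zeta\|_J<1/\beta\}$ and satisfies $|\omega(s+\zeta)|\le2\omega(s)$ for all such $s$ and $\zeta$.
\end{definition}

\begin{proposition}[Multiplicative comparison]\label{prop:compare}
There is a universal constant $C_0\ge1$ with the following property. Let $J$ have length $t\ge1$, and suppose that $\beta\ge\max\{2,t,\log(2mn)\}$ and $\lambda\ge C_0W\beta^8$. Then every $(J,\beta)$-stable function $\omega$ satisfies
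\[
\E\omega(AX)\le2\E\omega(AZ)+e^{-\beta}.
\]
\end{proposition}

We use Lindeberg's method on blocks of coordinates, as in \cite{HKM12,MZ13}. The coordinates that have already been replaced provide extra smoothing, an idea used for polytopes by Lopes \cite{Lo22}. The blocks are counted by a determinant argument known from the analysis of online leverage scores \cite{CMP20}.

\begin{proof}
We drop $J$ from the notation. Let $a_i=(w_{j_1,i},\dots,w_{j_t,i})^\top\in\R^t$ for $i\in[n]$, so that
\begin{equation}\label{eq:split}
w_{li}=r_{li}+\ip{\alpha_l}{a_i}.
\end{equation}
Put $\eps=1/\lceil C_1\beta^{13}\rceil$, where the universal constant $C_1\ge1$ is fixed at the end, and put $\mu=4tW^2/\lambda^2$. If $C_0$ is large enough in terms of $C_1$, then
\begin{equation}\label{eq:mu}
\mu\le4C_0^{-2}\beta^{-15}\le\eps/\log(2m/\eps)\le\eps.
\end{equation}

\textbf{Step 1: the blocks.} Color the elements of $[n]$ independently and uniformly with $1/\eps$ colors. For a given $l$ and a given color, the sum of $r_{li}^2/\sigma_l^2$ over the color class has mean at most $\eps$, and its terms are at most $\mu$ by \eqref{eq:regular}. By Chernoff's bound and \eqref{eq:mu}, it exceeds $3\eps$ with probability at most $e^{(e-1-3)\eps/\mu}\le\eps/(2m)$. So we can fix a coloring for which all these sums are at most $3\eps$.

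List the indices one color after another, and cut the list into consecutive blocks as follows. Let $\mathcal G$ be the union of the blocks formed so far, and let
\[
V_{\mathcal G}=\lambda^2I_t+\sum_{i\in\mathcal G}a_ia_i^\top.
\]
Add indices to the next block $\mathcal B$ until $\sum_{i\in\mathcal B}a_i^\top V_{\mathcal G}^{-1}a_i\ge\eps$ or the current color is exhausted. Each term of this sum is at most $\mu\le\eps$. Hence every block satisfies
\begin{equation}\label{eq:block}
\sum_{i\in\mathcal B}a_i^\top V_{\mathcal G}^{-1}a_i\le2\eps,\qquad\max_l\sum_{i\in\mathcal B}\frac{r_{li}^2}{\sigma_l^2}\le3\eps.
\end{equation}
A block that ends for the first reason multiplies $\det V_{\mathcal G}$ by at least $1+\eps$. Also, $\det V_{[n]}\le(1+n)^t\det V_\emptyset$ by the AM--GM inequality. So the number of blocks is at most
\begin{equation}\label{eq:nblocks}
\frac1\eps+\frac{2t\log(2n)}\eps\le\frac{3\beta^2}\eps.
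\end{equation}

\textbf{Step 2: expansion in one block.} Fix a block $\mathcal B$, and let $\mathcal G$ be the union of the earlier blocks. Set
\[
S=A\bigl(Z_{\mathcal G}+X_{(\mathcal G\cup\mathcal B)^c}\bigr),\qquad F(z)=\E\omega(S+Az),\qquad\Xi=F(0)+e^{-\beta},
\]
where $Z$ and $X$ are independent and $z\in\R^n$ is supported on $\mathcal B$. The function $F$ is smooth, since $\omega$ has bounded derivatives by Cauchy's estimates. Define
\[
b=V_{\mathcal G}^{-1}\sum_{i\in\mathcal B}z_ia_i,\qquad u_i=\ip{a_i}b\,1_{\{i\in\mathcal G\}},\qquad\zeta=A(z-u),
\]
and
\[
\varrho(z)^2=b^\top V_{\mathcal G}b=|u|^2+\lambda^2|b|^2,\qquad[z]=\varrho(z)+\max_l\frac{|\ip{r_l}z|}{\sigma_l}.
\]
We have $\sum_i(z_i-u_i)a_i=\lambda^2b$. So \eqref{eq:split} gives
\[
\zeta_l=\ip{r_l}z-\ip{r_l}u+\lambda^2\ip{\alpha_l}b.
\]
By \eqref{eq:sigma-basic} and the Cauchy--Schwarz inequality, the last two terms together are at most $\sigma_l\varrho(z)$ in absolute value. Hence $\|\zeta\|_J\le[z]$. Clearly also $|u|\le[z]$.

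Shifting $Z_{\mathcal G}$ by $\tau u$, we obtain for real $\tau$ that
\[
F(\tau z)=\E\bigl[\omega(S+\tau\zeta)\exp\bigl(\tau\ip uZ-\tau^2|u|^2/2\bigr)\bigr].
\]
The right side is holomorphic in the disc $\{\tau\in\mathbb C:|\tau|\,[z]<1/\beta\}$. By stability, H\"older's inequality and $\omega\le1$, its modulus there is at most
\[
C\E\bigl[\omega(S)e^{(\operatorname{Re}\tau)\ip uZ}\bigr]\le CF(0)^{1-1/\beta}e^{1/(2\beta)}\le C\Xi.
\]
Here we used that $v^{1-1/\beta}\le e(v+e^{-\beta})$ for all $v\ge0$. Let $F_1$ and $F_2$ be the linear and quadratic terms of the Taylor expansion of $F$ at $0$. Cauchy's estimates give $|F_j(z)|\le C\Xi(\beta[z])^j$ for $j=1,2$, and
\begin{equation}\label{eq:taylor}
|F(z)-F(0)-F_1(z)-F_2(z)|\le C\Xi(\beta[z])^3+1_{\{\beta[z]>1/2\}}.
\end{equation}
Indeed, if $\beta[z]\le1/2$ we sum the tail of the power series. Otherwise we use $|F(z)-F(0)|\le1$ and the bounds on $F_1$ and $F_2$.

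\textbf{Step 3: the replacement.} Let $z$ be distributed as $X_{\mathcal B}$ or as $Z_{\mathcal B}$. By \eqref{eq:block}, Lemma \ref{lem:moments}(a) and $m^{1/\beta}\le e$,
\[
\bigl\|\beta[z]\bigr\|_{\beta+3}\le\beta(\sqrt2+e\sqrt3)\sqrt{(\beta+3)\eps}\le\kappa:=10\beta^{3/2}\sqrt\eps.
\]
If $C_1$ is large, then $2\kappa\le1/e$, and Markov's inequality gives
\[
\Pr(\beta[z]>1/2)\le(2\kappa)^{\beta+3}\le8\kappa^3e^{-\beta}\le8\kappa^3\Xi.
\]
Thus \eqref{eq:taylor} yields
\[
\bigl|\E F(z)+e^{-\beta}-\Xi-\E F_2(z)\bigr|\le C\kappa^3\Xi,\qquad|\E F_2(z)|\le C\kappa^2\Xi.
\]
The value of $\E F_2(z)$ is the same for the two laws of $z$. For small $\kappa$ it follows that
\[
\E F(X_{\mathcal B})+e^{-\beta}\le(1+C\kappa^3)\bigl(\E F(Z_{\mathcal B})+e^{-\beta}\bigr).
\]
We multiply these inequalities over all blocks. By \eqref{eq:nblocks}, the total factor is at most $\exp(C\beta^{13/2}\sqrt\eps)$, which is at most $2$ when $C_1$ is large. Therefore $\E\omega(AX)+e^{-\beta}\le2(\E\omega(AZ)+e^{-\beta})$.
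\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}

Let $D$ and $\eta_0$ be given by Proposition \ref{prop:gauss} with $\delta$ replaced by $\delta/(32\log_2(8n))$. Choose, in this order,
\begin{gather*}
\eta=\eta_0/44,\qquad t=\lfloor2D\log_2(2n)\rfloor+1,\qquad K=\bigl\lceil\log_2\bigl(64(tm+1)/\delta\bigr)\bigr\rceil,\qquad K'=K\log(4n),\\
\beta=C_2\,tK'/\eta,\qquad\lambda=C_0W\beta^8,
\end{gather*}
where $C_2$ is a large universal constant. Then $1/\eta\lesssim L^8$, $t\lesssim L^3$, $\beta\lesssim L^{13}$ and $\lambda\lesssim WL^{104}$. Moreover, $\beta$ satisfies the assumption of Proposition \ref{prop:compare}, and
\begin{equation}\label{eq:param}
(tm+1)2^{1-K}\le\delta/32,\qquad m^te^{-\beta}\le\delta/8.
\end{equation}
Call $x\in P$ \emph{exceptional} if for every subspace $H$ with $\dim H\le t$ there is an $l$ with
\[
\dist(w_l,H)>s_l(x)/\eta+16\lambda.
\]
It is enough to show that $X$ is exceptional with probability at most $\delta$.

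\textbf{Step 1: a partition of unity.} For a tuple $I$ and $s\in\R^m$, define
\begin{gather*}
a_l^I(s)=\frac{(\sigma_l(I)/\lambda)^K}{1+\exp\bigl\{K'\bigl(\frac{s_l}{\eta\sigma_l(I)}-2\bigr)\bigr\}},\qquad
p_l^I(s)=\frac{a_l^I(s)}{8^K+\sum_{l'}a_{l'}^I(s)},\\
\chi^I(s)=\Bigl(1+\sum_l\exp\Bigl\{-K\Bigl(\frac{s_l}{\eta\sigma_l(I)}+1\Bigr)\Bigr\}\Bigr)^{-1}.
\end{gather*}
These weights describe a random process that starts from the empty tuple. In state $I$ it appends $l$ with probability $p_l^I$, and it stops with the remaining probability. The process prefers constraints that are nearly tight or violated, and among those it prefers the ones with the largest $\sigma_l(I)$. The function $\chi^I$ is a smooth indicator of $P$. Smoothing by exponential weights is standard for polytopes; see \cite{CCK13}. For $J\in[m]^t$, set
\begin{equation}\label{eq:omega}
\omega_J=\chi^J\prod_{k=1}^tp_{j_k}^{J_{k-1}},\qquad\text{so that}\qquad\sum_{J\in[m]^t}\omega_J\le1.
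\end{equation}

We check that $\omega_J$ is $(J,\beta)$-stable. Replace $s$ by $s+\zeta$ with $\|\zeta\|_J<1/\beta$. Since $\sigma_l(J)\le\sigma_l(J_k)$, each exponent above changes by at most $K'/(\eta\beta)=1/(C_2t)$ in modulus. So each exponential is multiplied by a number within $2/(C_2t)$ of $1$. A bound of this kind on the relative change passes to sums of positive terms. It grows by at most a constant factor when we take a reciprocal or a product of two terms. Hence no denominator vanishes, and each of the $t+1$ factors in \eqref{eq:omega} has relative change at most $C/(C_2t)$. For large $C_2$, this gives $|\omega_J(s+\zeta)|\le2\omega_J(s)$.

Write $s(x)=\theta-Ax$ for the vector of slacks. Stability is preserved by the substitution $s\mapsto\theta-s$. So Proposition \ref{prop:compare} and \eqref{eq:param} give
\begin{equation}\label{eq:transfer}
\E\sum_J\omega_J(s(X))\le2\E\sum_J\omega_J(s(Z))+\delta/8.
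\end{equation}

\textbf{Step 2: the process survives at exceptional points.} Let $x$ be exceptional, and let $I$ have length at most $t$. By \eqref{eq:sigma-basic} and the definition applied to $H_I$, some $l$ satisfies $\sigma_l(I)\ge16\lambda$ and $s_l(x)\le\eta\sigma_l(I)$. For this $l$ we have $a_l^I\ge16^K/2$. So the process stops in state $I$ with probability at most $2^{1-K}$, and it makes $t$ steps with probability at least $1/2$. Since $x\in P$, we also have $\chi^J\ge(1+me^{-K})^{-1}\ge1/2$. Thus
\begin{equation}\label{eq:lower}
\Pr(X\text{ is exceptional})\le4\E\sum_J\omega_J(s(X)).
\end{equation}

\textbf{Step 3: the process rarely survives at Gaussian points.} Let $\mathcal R=\{2^i\lambda:i\in\mathbb Z,\ 0\le i\le\log_2(4n)\}$. For $\varrho\in\mathcal R$, consider the enlarged polytope
\[
P^\varrho=\{x:s_l(x)+4\eta\varrho\ge0\text{ for all }l\}.
\]
Let $\mathcal E$ be the union over $\varrho\in\mathcal R$ of the sets that Proposition \ref{prop:gauss} excludes for $P^\varrho$. Then $\gamma(\mathcal E)\le\delta/32$. We claim that if $x\notin\mathcal E$, then for every $J\in[m]^t$ at least one of the $t+1$ factors in \eqref{eq:omega} is smaller than $2^{1-K}$ at $s=s(x)$.

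Suppose not, and put $\tau_k=\sigma_{j_k}(J_{k-1})$. From $p_{j_k}^{J_{k-1}}\ge2^{1-K}$ we get $a_{j_k}^{J_{k-1}}\ge4^K$. Since $\tau_k\le2n\lambda$ and $K'\ge K\log(2n)$, this implies
\begin{equation}\label{eq:chosen}
\tau_k\ge4\lambda,\qquad s_{j_k}\le3\eta\tau_k.
\end{equation}
Next let $l$ be an index with $s_l<0$. For every $k$,
\[
\Bigl(\frac{\tau_k}\lambda\Bigr)^K\ge a_{j_k}^{J_{k-1}}\ge2^{1-K}a_l^{J_{k-1}}\ge\Bigl(\frac{\sigma_l(J_{k-1})}{2\lambda}\Bigr)^K,
\]
and so $\sigma_l(J)\le2\tau_k$. From $\chi^J\ge2^{1-K}$ we get $s_l\ge-2\eta\sigma_l(J)$. Hence $s_l\ge-4\eta\tau$ for all $l\in[m]$, where $\tau=\min_k\tau_k$.

Choose $\varrho\in\mathcal R$ with $\tau\le\varrho<2\tau$. Then $x\in P^\varrho$. As $x\notin\mathcal E$, there is a subspace $H$ with $\dim H\le D$ such that, by \eqref{eq:chosen},
\[
\dist(w_{j_k},H)\le\frac{s_{j_k}+4\eta\varrho}{\eta_0}\le\frac{11\eta\tau_k}{\eta_0}=\frac{\tau_k}4\qquad\text{for all }k\in[t].
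\]
Lemma \ref{lem:volume} now gives $t\le2D\log_2(2n)$. This contradicts the choice of $t$ and proves the claim.

At each step, the process uses a transition of probability less than $2^{1-K}$ with probability at most $m2^{1-K}$. So the claim shows that $\sum_J\omega_J(s(x))\le(tm+1)2^{1-K}$ for $x\notin\mathcal E$. By \eqref{eq:param} and \eqref{eq:omega},
\[
\E\sum_J\omega_J(s(Z))\le\gamma(\mathcal E)+\delta/32\le\delta/16.
\]
With \eqref{eq:transfer} and \eqref{eq:lower}, this shows that $X$ is exceptional with probability at most $\delta$. \qed

\section{Proofs for Sections \ref{sec:switch} and \ref{sec:prg}}\label{sec:proof2}

In this section the weights are integers.

\subsection{Integer vectors near a subspace}

The following lemma uses a maximal dissociated set, as in the work of Chang \cite{Ch02}.

\begin{lemma}\label{lem:sparse}
Let $H$ be a subspace with $\dim H\le t$, and let $\mathcal L\subset[m]$ satisfy $\dist(w_l,H)\le\Theta$ for all $l\in\mathcal L$. Let $q_0$ be a positive integer with $2^{q_0}>(1+2q_0W\sqrt n)^t$. Then there is a set $\mathcal L_0\subset\mathcal L$ with $|\mathcal L_0|<q_0$ such that every $w_l$, $l\in\mathcal L$, is a linear combination of the $w_j$, $j\in\mathcal L_0$, plus a vector with at most $(1+q_0\Theta)^2$ nonzero entries.
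\end{lemma}

\begin{proof}
Call a subset of $\mathcal L$ dissociated if every nontrivial combination of its vectors with coefficients in $\{-1,0,1\}$ has norm greater than $1+q_0\Theta$.

Consider any $q_0$ elements of $\mathcal L$. The projections onto $H$ of their $2^{q_0}$ subset sums lie in a ball of radius $q_0W\sqrt n$. By a comparison of volumes, two of these projections are within distance $1$ of each other. The difference of the two subset sums then has norm at most $1+q_0\Theta$. So a dissociated set has fewer than $q_0$ elements.

Let $\mathcal L_0$ be a maximal dissociated set, and let $l\in\mathcal L\setminus\mathcal L_0$. Some combination of $w_l$ and the $w_j$, $j\in\mathcal L_0$, with coefficients in $\{-1,0,1\}$ and a nonzero coefficient on $w_l$, has norm at most $1+q_0\Theta$. This combination is an integer vector, so it has at most $(1+q_0\Theta)^2$ nonzero entries.
\end{proof}

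\subsection{Proof of Theorem \ref{thm:switch}}

Write the conclusion of Theorem \ref{thm:structure} as
\begin{equation}\label{eq:good}
\dim H\le D,\qquad\dist(w_l,H)\le\Gamma s_l(x)+\Theta\quad\text{for all }l,
\end{equation}
where $D\lesssim L^3$ is a positive integer, $1\le\Gamma\lesssim L^8$ and $W\le\Theta\lesssim WL^{104}$. Put
\[
t=\lfloor2D\log_2(2n)\rfloor+1,\qquad\eps=\frac1{16\Gamma},\qquad k=2\bigl\lceil\log\bigl((m+1)^{t+1}/\delta\bigr)\bigr\rceil.
\]
Let $C_3\ge1$ be a large universal constant. Let $p$ be the largest power of $1/2$ with $p\le\eps^2/(C_3k)$, and use the regularized distances \eqref{eq:sigma} with
\[
\lambda=\max\{\Theta,\ C_3k\sqrt t\,W/\eps\}.
\]
Let $q_0$ be the least positive integer with $2^{q_0}>(1+2q_0W\sqrt n)^t$, and set $q=t+q_0$ and $h=\lfloor(1+8q_0\lambda)^2\rfloor$. We have $t\lesssim L^4$, $q_0\lesssim L^5$ and $\lambda\lesssim WL^{104}$. So the parameters have the stated sizes.

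\textbf{The function $e_T$.} Define
\[
e_T(z)=\sum_J\sum_{l=1}^m1\bigl\{|\ip{r_l(J)}{z_T}|>\eps\sigma_l(J)\bigr\},
\]
where $J$ runs over the tuples of length at most $t$. There are at most $(m+1)^{t+1}$ terms, and each is determined by at most $t+1\le q$ fixed $T$-queries.

Let $T$ be $(k,p)$-random, and fix $J$ and $l$. The variable $\xi=\ip{r_l(J)}{X_T}/\sigma_l(J)$ is a sum of $k$-wise independent centered variables. Their variances add up to at most $p$, and by \eqref{eq:regular} each is bounded by $2\sqrt tW/\lambda$. Since $k$ is even, $\E\xi^k$ is the same as under full independence. Lemma \ref{lem:moments}(b) gives, for large $C_3$,
\[
\|\xi\|_k\le C\bigl(\sqrt{kp}+k\sqrt t\,W/\lambda\bigr)\le\eps/e.
\]
Hence $\Pr(|\xi|>\eps)\le e^{-k}$, and so $\E e_T(X)\le\delta$.

\textbf{The tree.} Fix $T$ and $y$, and write $x=z_T+y_{T^c}$. The tree maintains the tuple $J$ of the constraints queried so far, starting from the empty tuple. The answers determine the predicted slacks
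\[
\hat s_l:=\theta_l-\ip{w_l}{y_{T^c}}-\sum_i\alpha_{li}(J)\ip{w_{j_i}}{z_T}=s_l(x)+\ip{r_l(J)}{z_T}.
\]
Call $l$ \emph{light} if $\sigma_l(J)<8\lambda$. The tree repeatedly applies the first of the following rules that is applicable.
\begin{enumerate}
\item If $J$ has length $t$, output $0$.
\item If some $l$ is not light and has $\hat s_l\le\eps\sigma_l(J)$, query the least such $l$ and append it to $J$.
\item Output $1$ if $s_l(x)\ge0$ for all light $l$, and output $0$ otherwise.
\end{enumerate}
To carry out Rule 3, apply Lemma \ref{lem:sparse} to $H_J$ and the light constraints, with $8\lambda$ in place of $\Theta$, and query the elements of $\mathcal L_0$. Given the answers, each light constraint is equivalent to a condition on at most $h$ coordinates of $z$. The conjunction of these conditions is a CNF formula of width at most $h$. So the output $g_{T,y}$ satisfies (a).

\textbf{Correctness.} Suppose that $e_T(z)=0$. Then $|\hat s_l-s_l(x)|\le\eps\sigma_l(J)$ for all $l$ throughout the run. If the output is $1$, then the light constraints hold, and the others have $s_l(x)\ge\hat s_l-\eps\sigma_l(J)>0$. Thus $f(x)=1$, which proves (b).

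Conversely, suppose that $e_T(z)=0$, that $f(x)=1$, and that \eqref{eq:good} holds for some $H$. Every $l$ appended by Rule 2 satisfies $\sigma_l(J)\ge8\lambda$ and $s_l(x)\le2\eps\sigma_l(J)$. Therefore
\[
\dist(w_l,H)\le2\eps\Gamma\sigma_l(J)+\Theta\le\sigma_l(J)/4.
\]
By Lemma \ref{lem:volume}, the length of $J$ never reaches $t$. So the run ends with Rule 3, and the output is $1$.

For every $T$, the point $X_T+Y_{T^c}$ is uniform on the cube. By Theorem \ref{thm:structure}, the probability that $g_{T,Y}(X)\ne f_{T,Y}(X)$ is therefore at most $\E e_T(X)+\delta\le2\delta$. This proves (c). \qed

\subsection{Proof of Theorem \ref{thm:prg}}

We first assign a fraction $p$ of the coordinates. A one-sided bound will be sufficient.

\begin{lemma}\label{lem:step}
Let $k$ and $p$ be as in Theorem \ref{thm:switch}. There is a random vector $V\in\cube$, generated in polynomial time from $O(W^4L^{440})$ random bits, with the following property. If $T$ is $(k,p)$-random and $T,V,Y$ are independent, then every intersection $f$ of $m$ halfspaces of weight $W$ satisfies
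\[
\E f(V_T+Y_{T^c})\ge\E f(X)-6\delta.
\]
\end{lemma}

\begin{proof}
A $(q,h)$-tree has at most $N=(2nW+1)^q$ leaves. A CNF formula $\phi$ of width at most $h$ has at most $(2n+1)^h$ distinct clauses. By Lemma \ref{lem:prg-tools}(a), there is a multilinear polynomial $\pi$ of degree at most $d\lesssim W^4L^{438}$ with
\[
\pi\le\phi\text{ on }\cube,\qquad\E[\phi(X)-\pi(X)]\le\delta/N.
\]
It has at most $(n+1)^d$ monomials, and each coefficient is bounded by $\E|\pi(X)|\le2$. Set
\[
\delta_0=\frac{\delta}{4N(n+1)^d(m+1)^q}.
\]
Let $V$ be the output of the generator in Lemma \ref{lem:prg-tools}(b) for width $(2nW+1)^{q+1}$ and error $\delta_0$. It uses $O(W^4L^{440})$ random bits. A branching program of this width can keep track of the partial sums of $q+1$ linear forms of weight $W$. So $V$ fools, with error $\delta_0$, every $\{0,1\}$-valued function of $q+1$ such forms. In particular, for every $T$,
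\begin{equation}\label{eq:e-fooled}
\E e_T(V)\le\E e_T(X)+\delta.
\end{equation}

Now fix $T$, $y$ and a leaf of the tree for $g_{T,y}$. Let $\ell$ be the indicator of reaching this leaf, let $\phi$ be its formula, and let $\pi$ be as above. The function $\ell$ is determined by $q$ fixed forms. A monomial $\prod_{i\in S}z_i$ is determined by the form $\sum_{i\in S}z_i$. So the product of $\ell$ and a monomial is a difference of two functions that $V$ fools. Therefore
\[
\E[\ell\phi(V)]\ge\E[\ell\pi(V)]\ge\E[\ell\pi(X)]-4(n+1)^d\delta_0\ge\E[\ell\phi(X)]-2\delta/N.
\]
Summing over the leaves gives $\E g_{T,y}(V)\ge\E g_{T,y}(X)-2\delta$. We now average over $T$ and $Y$, and use Theorem \ref{thm:switch} and \eqref{eq:e-fooled}:
\[
\E f_{T,Y}(V)\ge\E g_{T,Y}(V)-\E e_T(V)\ge\E g_{T,Y}(X)-4\delta\ge\E f(X)-6\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prg}]
We iterate Lemma \ref{lem:step} in the manner of \cite{AW85}. Apply it with $\delta'=e^{-C_4L}$ in place of $\delta$, and put $R=\lceil p^{-1}\log(n/\delta')\rceil$. Since $R\lesssim(C_4L)^{22}$, a large universal constant $C_4$ ensures that
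\begin{equation}\label{eq:R}
(6R+1)\delta'\le e^{-L}\le\delta/m.
\end{equation}
Let $(T_1,V_1),\dots,(T_R,V_R)$ be independent copies of $(T,V)$, where $T$ is generated by Lemma \ref{lem:prg-tools}(c). The generator $G$ takes its $i$-th output coordinate from $V_j$, where $j$ is the first index with $i\in T_j$. If there is no such index, the coordinate is $1$. The seed length is $O(RW^4L^{440})=O(W^4L^{462})$, and $G$ runs in polynomial time.

For $0\le j\le R$, let $X^{(j)}$ agree with the output of $G$ on $T_1\cup\dots\cup T_j$ and with $Y$ elsewhere. Condition on the first $j-1$ pairs. After the assigned values are substituted, $f$ is again an intersection of $m$ halfspaces of weight $W$, with zero coefficients on the assigned coordinates. So Lemma \ref{lem:step} gives
\[
\E f(X^{(j)})\ge\E f(X^{(j-1)})-6\delta'.
\]
The vector $X^{(0)}$ is uniform, and $X^{(R)}$ differs from $G(U)$ with probability at most $n(1-p)^R\le\delta'$. By \eqref{eq:R},
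\begin{equation}\label{eq:onesided}
\E f(G(U))\ge\E f(X)-\delta/m.
\end{equation}

For the opposite inequality, write $1-f=\sum_{l=1}^mf^{(l)}$, where $f^{(l)}$ is the indicator that $l$ is the first violated constraint. On the cube, $\ip{w_l}x>\theta_l$ is equivalent to $\ip{-w_l}x\le-\lfloor\theta_l\rfloor-1$. So each $f^{(l)}$ is an intersection of at most $m$ halfspaces of weight $W$. Applying \eqref{eq:onesided} to each $f^{(l)}$ and summing gives $\E f(G(U))\le\E f(X)+\delta$. This proves \eqref{eq:fool}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:boolean}}

By M\"obius inversion, $F(f_1,\dots,f_b)=\sum_{S\subset[b]}c_S\prod_{j\in S}f_j$ with $|c_S|\le2^{|S|}$, so that $\sum_S|c_S|\le3^b$. Each product is an intersection of at most $bm$ halfspaces of weight $W$. Apply Theorem \ref{thm:prg} with $bm$ halfspaces and error $3^{-b}\delta$. \qed

\appendix

\section{Technical tools}

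\subsection{Probability inequalities}

\begin{lemma}\label{lem:gauss-tools}
Let $Q$ be a closed convex set with $\gamma(Q)>0$.
\begin{enumerate}
\item[(a)] $\E\dist(Z,Q)^2\le2\log(1/\gamma(Q))$.
\item[(b)] The function $s\mapsto\gamma(sQ)$ is log-concave on $(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Marton's consequence of Talagrand's transportation inequality \cite{Ta96}, applied to $\gamma(\cdot\mid Q)$; see \cite[Lemma 6]{Co26}. Part (b) follows from the log-concavity of $\gamma$ \cite{Pr71}, because $sQ+s'Q=(s+s')Q$ for $s,s'>0$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $k\ge2$.
\begin{enumerate}
\item[(a)] If $\xi_1,\xi_2,\dots$ are independent random signs or independent standard Gaussian variables, and $v_1,v_2,\dots$ are finitely many vectors in a Euclidean space, then
\[
\Bigl\|\,\Bigl|\sum_i\xi_iv_i\Bigr|\,\Bigr\|_k\le\sqrt k\,\Bigl(\sum_i|v_i|^2\Bigr)^{1/2}.
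\]
\item[(b)] If $\xi_1,\xi_2,\dots$ are finitely many independent centered variables with $|\xi_i|\le M$ and $\sum_i\E\xi_i^2\le v$, then $\|\sum_i\xi_i\|_k\lesssim\sqrt{kv}+kM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Khintchine's inequality, extended to vectors by Minkowski's inequality. Part (b) is the moment form of Bernstein's inequality. See \cite{BLM13}.
\end{proof}

\subsection{Known pseudorandom objects}

\begin{lemma}\label{lem:prg-tools}
Let $\eps\in(0,1)$.
\begin{enumerate}
\item[(a)] For every CNF formula $\phi$ with at most $S\ge1$ clauses, there is a multilinear polynomial $\pi$ of degree $O(\log^2(2S/\eps))$ such that $\pi\le\phi$ on $\cube$ and $\E[\phi(X)-\pi(X)]\le\eps$.
\item[(b)] There is a polynomial-time generator with seed length $O(\log(2n)\log(2nS/\eps))$ that $\eps$-fools all branching programs of width $S$ that read $z_1,\dots,z_n$ once, in this order.
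\item[(c)] If $p$ is a power of $1/2$, a $(k,p)$-random subset of $[n]$ can be generated in polynomial time from $O(k\log(2n/p))$ random bits.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the sandwiching form of Bazzi's theorem \cite{Ba09,Ra09}. Part (b) is due to Nisan \cite{Ni92}. For (c), evaluate a random polynomial of degree less than $k$ over a field of characteristic $2$ with at least $\max\{n,1/p\}$ elements. Put $i$ in the set if the $i$-th value lies in a fixed subset of density $p$.
\end{proof}

\end{document}
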